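\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Th{\operatorname{Th}}
\def\tp{\operatorname{tp}}
\def\End{\operatorname{End}}
\def\GL{\operatorname{GL}}
\def\Mat{\operatorname{Mat}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CC{\mathcal C}
\def\DD{\mathfrak D}
\def\FF{\mathcal F}
\def\II{\mathcal I}
\def\KK{\mathcal K}

\begin{document}

\title{K\"ahler families of simple manifolds that are not isotrivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact K\"ahler fivefold fibred over a curve whose general fibres are strongly minimal complex tori of varying isogeny class.
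This answers a question of Campana and Pillay negatively, and refutes the conjecture that the first-order theory of compact K\"ahler manifolds is nonmultidimensional.
Among K\"ahler fibrations whose general fibres are simple and have good minimal models, we determine all failures of isotriviality.
They come from compact Shimura varieties, and occur in fibre dimension $n$ exactly when $n$ is even and at least $4$, or is a product of at least three primes.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The holomorphic images of compact K\"ahler manifolds, called {\em K\"ahler-type} varieties, are the sorts of a first-order structure $\CC$ whose basic relations are the complex-analytic subsets of finite products of sorts.
By work of Zilber~\cite{zilber}, $\Th(\CC)$ eliminates quantifiers and each sort has finite Morley rank.
Moosa~\cite{sat} deduced from the compactness of Douady components that each sort is {\em essentially saturated}: a countable language suffices for all its definable sets.
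Moosa, Moraru and Toma~\cite{mmt} then found a non-K\"ahler surface with this property, by exploiting the rigidity of certain strongly minimal Inoue surfaces.

How complicated $\Th(\CC)$ is depends on whether its own minimal pieces are rigid.
These pieces are the curves, all of which are finite covers of the projective line, and the {\em simple} varieties: those of dimension at least two whose general point lies on no proper subvariety of positive dimension.
Campana and Pillay asked the following (see~\cite[Question~1.3]{campana06}).
{\em If a compact K\"ahler manifold is fibred with simple general fibres, must those fibres be bimeromorphic to one another?}
The weaker assertion that they are in generically finite-to-finite correspondence is the {\em nonmultidimensionality conjecture}, Conjecture~II of Moosa and Pillay~\cite{mp}.
Without the K\"ahler hypothesis it fails, as Pillay and Scanlon~\cite{ps} showed using a family of tori studied by Lieberman.
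With the K\"ahler hypothesis, Campana~\cite{campana06} proved isotriviality for non-projective irreducible hyperk\"ahler fibres and for non-projective tori that are ``irreducible in weight two''.
This gives the conjecture for fibres of dimension two~\cite[Corollary~6.5]{mp}.
More recently, Campana~\cite[Conjecture~3(2)]{campana26} made isotriviality over bases of algebraic dimension zero the hypothesis of his structure theorem for K\"ahler manifolds without meromorphic functions.
He points out that even the case of fibres with a singular symplectic model does not seem to follow directly from the known Torelli theorems.

We show here that {\em the nonmultidimensionality conjecture is false}.
Call an integer $n$ {\em admissible} if it is even and at least $4$, or is a product of at least three primes, not necessarily distinct.
The odd admissible numbers are $27,45,63,\dots$.
{\em For every admissible $n$ there is a compact K\"ahler manifold fibred over a curve in $n$-dimensional tori, all but countably many of them simple, such that each isogeny class occurs only countably often} (Theorem~\ref{existence}).
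It follows that $\Th(\CC)$ has the dimensional order property, and that the theory of a single K\"ahler fivefold can have the maximal number of models in every uncountable cardinality (Corollary~\ref{dop}).

We then identify what is true in place of the conjecture.
{\em A K\"ahler fibration whose general fibres are simple and have good minimal models is isotrivial, unless their dimension is admissible and they are bimeromorphic to finite quotients of the members of an explicit family of tori over a compact Shimura variety} (Theorem~\ref{classification}).
In particular Campana's recent conjecture holds for these fibrations.
The hypothesis on minimal models enters only in Section~\ref{final}.
It is known in dimension at most three, and recent preprints imply it in every dimension (see Remark~\ref{status}).
None of our proofs relies on those preprints.

The examples exploit the fact that a K\"ahler class need not be rational.
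An arithmetic monodromy group can be noncompact at one place of a number field and compact at the others.
The first place supplies moduli.
At the others one can rotate the complex structure, and the polarisation with it, until no rational polarisation survives.
The closest precedents are Shimura's quaternionic curves and the non-rigid families of abelian varieties found by Faltings~\cite{faltings} and classified by Saito~\cite{saito}.
Like Saito's, our classification rests on Deligne's analysis of the flat endomorphisms of a variation of Hodge structure.
Deformations of K\"ahler torus fibrations in the opposite direction, towards projective ones, were studied by Claudon~\cite{claudon}.

\smallskip

Throughout, a {\em variety} is compact, reduced and irreducible.
A subset of a variety is {\em large} if no countable union of proper analytic subsets contains it, and a property holds for {\em general} points if the set where it fails is not large.
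A {\em fibration} is a holomorphic surjection with connected fibres between connected compact K\"ahler manifolds.
It is {\em isotrivial} if its general fibres are bimeromorphic to one another.
Two varieties are {\em isogenous} if some subvariety of their product, an {\em isogeny}, is surjective and generically finite over both.

\bigskip
\section{Preliminaries}

\noindent
For a holomorphic map $X\to S$ we write $D(X/S)$ for the reduced relative Douady space.
Its points are the compact analytic subspaces of the fibres, and it carries a flat universal family.

\begin{fact}[Fujiki~\cite{fujiki78,fujiki79,fujiki82}, Varouchas~\cite{varouchas}]
\label{douady}
If $X$ and $S$ are compact K\"ahler spaces, then $D(X/S)$ has countably many irreducible components, each compact and of K\"ahler-type.
Every K\"ahler-type variety has a modification that is a K\"ahler manifold.
\end{fact}

This lets us pass from individual fibres to families.
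We will use freely that, in a flat proper family over a variety, if one fibre is reduced and irreducible then so are all fibres over a nonempty Zariski open set.

\begin{lemma}
\label{spread}
Let $S$ be a connected compact K\"ahler manifold.
\begin{itemize}
\item[(a)]
Suppose $X\to S$ is a holomorphic map from a compact K\"ahler space, and $\Xi\subseteq D(X/S)$ has large image in $S$.
Then some subvariety $D\subseteq D(X/S)$ maps onto $S$ and has $\Xi\cap D$ as a Zariski dense subset.
\item[(b)]
Suppose $X\to S$ and $Y\to S$ are fibrations, with $X_s$ and $Y_s$ bimeromorphic (respectively, isogenous) for a large set of $s$.
Then the same holds for all $s$ in a nonempty Zariski open set, and is witnessed by members of a single definable family of subsets of $X\times Y$.
\end{itemize}
\end{lemma}

\begin{proof}
By Fact~\ref{douady} there are subvarieties $D$ for which $\Xi\cap D$ has large image.
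One of least dimension satisfies~(a).

For~(b), apply~(a) to $X\times_SY$ and the set $\Xi$ of bimeromorphic graphs (respectively, isogenies) between smooth fibres.
A nonempty Zariski open subset of $D$ parametrises subvarieties of the right dimension.
For these, it is a definable condition that both projections be surjective, and also that they be generically injective.
A Zariski dense definable set contains a nonempty Zariski open set, by quantifier elimination.
Apply this first in $D$ and then to the image in $S$.
\end{proof}

Simplicity is an isogeny invariant.
Note that an abelian variety is never simple in our sense.

\begin{fact}
\label{simple}
\begin{itemize}
\item[(a)]
A simple manifold has no nonconstant meromorphic functions, and only finitely many prime divisors.
\item[(b)]
A torus of dimension at least two is simple if and only if it is not projective and has no nonzero proper subtorus.
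It is then strongly minimal, that is, its proper analytic subsets are finite.
\item[(c)]
Every subvariety of a product of two simple tori is a translate of a subtorus.
So for simple tori ``isogenous'' has its usual meaning.
\end{itemize}
\end{fact}

The finiteness in~(a) is Krasnov's theorem~\cite{krasnov}.
Parts~(b) and~(c) follow from Ueno's theorem that a subvariety of a torus, taken modulo its connected stabiliser, lies in a translate of an abelian variety~\cite[Theorem~10.9]{ueno}.

Next we recall how families of tori are described by linear algebra.
Let $\Lambda$ be a lattice of rank $2n$ and put $V=\Lambda\otimes\Q$.
A real alternating form $\omega$ {\em polarises} a complex structure $J$ on $V_\R$ if $\omega(x,Jy)$ is symmetric and positive definite.
The torus $(V_\R/\Lambda,J)$ is projective exactly when some rational form polarises $J$.

\begin{definition}
A {\em variation} over a connected complex manifold $S$, with universal cover $\widetilde S$, consists of
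\begin{itemize}
\item a representation $\rho:\pi_1(S)\to\GL(\Lambda)$,
\item a $\rho$-equivariant family $(J_s:s\in\widetilde S)$ of complex structures on $V_\R$ such that $\ker(J_s+i)\subset V_\C$ depends holomorphically on $s$, and
\item a $\rho$-invariant real alternating form $\omega$ polarising every $J_s$.
\end{itemize}
\end{definition}

We stress that $\omega$ need not be rational.
Identify $\widetilde S\times V_\R$ with the holomorphic vector bundle whose fibres are $V_\C/\ker(J_s+i)$.
The constant sections are holomorphic, so $(\widetilde S\times V_\R/\Lambda)/\pi_1(S)\to S$ is a smooth holomorphic family of tori $T_s=(V_\R/\Lambda,J_s)$ with a zero section.
The following is well known.

\begin{lemma}
\label{kahler}
If $S$ is a compact K\"ahler manifold, so is the total space of this family.
\end{lemma}

\begin{proof}
The pullback of $\omega$ to $\widetilde S\times V_\R$ is closed and descends to the quotient.
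Each tangent space is the direct sum of two complex subspaces, tangent to a constant section and to a fibre.
The first lies in the kernel of our form, and on the second the form is positive of type $(1,1)$.
Adding the pullback of a K\"ahler form on $S$ gives a K\"ahler form.
\end{proof}

\begin{fact}
\label{fixedpart}
Consider a variation over a Zariski open subset of a compact K\"ahler manifold, and let $A\subseteq\End_\Q(V)$ be the commutant of the image of $\rho$.
Then $A$ is semisimple.
For each $a\in A_\R$, the commutator $[J_s,a]$ lies in $A_\R$ and is independent of $s$.
\end{fact}

These are the semisimplicity theorem and the theorem of the fixed part, the latter applied to $\End(V)$.
See~\cite[Theorems~7.22 and~7.25]{schmid}, and~\cite[1.11--1.13]{deligne} for polarisations that are not rational.

\bigskip
\section{Twisted Kuga families}
\label{kuga}

\noindent
In this section we construct the counterexamples.
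They belong to the following class, which Section~\ref{tori} will show to be the only source of moduli for simple tori.

\begin{definition}
\label{datum}
A {\em twisted Kuga datum} consists of a lattice $\Lambda$, a simple unital $\Q$-subalgebra $A\subseteq\End_\Q(V)$, a symplectic form $\omega$ on $V_\R$, a decomposition $A_\R=A'\times A''$ into nonzero algebras, and an element $I\in A''$.
Writing $V_\R=V'\oplus V''$ for the induced decomposition, we require that
\begin{itemize}
\item[(i)] $V'$ and $V''$ are $\omega$-orthogonal;
\item[(ii)] the algebraic group $G$ of $A$-linear automorphisms preserving $\omega$ is defined over $\Q$;
\item[(iii)] $I$ is a complex structure on $V''$ polarised by $\omega$;
\item[(iv)] the set $\DD$ of $A'$-linear complex structures on $V'$ polarised by $\omega$ has more than one element.
\end{itemize}
\end{definition}

Thus on $V'$ the complex structure commutes with the algebra, while on $V''$ it belongs to the algebra.
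Let $\Gamma$ be the group of elements of $G(\R)\cap\GL(\Lambda)$ congruent to $1$ modulo $3$.
It is torsion-free.

\begin{lemma}
\label{compact}
The set $\DD$ is a bounded symmetric domain, and $M=\Gamma\backslash\DD$ is a compact projective manifold.
\end{lemma}

\begin{proof}
By~(i), $G(\R)=G'\times G''$, with the factors acting on $V'$ and $V''$.
The group $G''$ preserves $\omega$ and commutes with $I$, so it is compact.
Fix $j_0\in\DD$ and give $V'$ the inner product $\omega(x,j_0y)$.
We have $j_0\in G'$, and the transpose of $g\in G'$ is $j_0g^{-1}j_0^{-1}\in G'$.
Hence $G$ is reductive.

If $j\in\DD$ then $jj_0^{-1}$ is symmetric and positive definite, its real powers lie in $G'$, and its square root conjugates $j_0$ to $j$.
So $\DD$ is connected, and $G(\R)$ acts on it transitively with compact stabilisers.
Inside the Siegel space of $(V',\omega)$ it is cut out by the complex-analytic condition that $\ker(j+i)$ be $A'$-stable.
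It is also preserved by the symmetry at each of its points $j$, which is conjugation by $j$.
It is therefore a bounded symmetric domain, on which $\Gamma$ acts freely and properly discontinuously.

By the compactness criterion for arithmetic quotients~\cite{bhc}, $\Gamma\backslash G(\R)$ is compact provided $G$ has no nontrivial cocharacter defined over $\Q$.
Suppose it had one, and let $0\neq U\subseteq V$ be a weight space of nonzero weight.
Then $U$ is a vector space over the centre $E$ of $A$, so $U_\R$ is free over $E_\R$ and $U_\R\cap V''\neq0$.
This contradicts the compactness of $G''$.
Finally, a compact free quotient of a bounded domain is projective, by Kodaira's theorem.
\end{proof}

Since $\Gamma$ commutes with $I$, the complex structures $j\oplus I$, for $j\in\DD$, form a variation over $M$.
We call the associated family of tori $\KK\to M$ a {\em twisted Kuga family}.
By Lemma~\ref{kahler}, $\KK$ is a compact K\"ahler manifold.
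Two fibres are isogenous as tori only if their complex structures are conjugate under the countable group $\GL(V)$.
Hence
\begin{equation}
\label{countable}
\text{each isogeny class of tori occurs over only countably many points of $M$.}
\end{equation}
It remains to arrange that the fibres be simple.

\begin{theorem}
\label{existence}
For every admissible $n$ there is a smooth family $X\to S$ of $n$-dimensional complex tori, with a zero section, over a smooth projective curve, such that
\begin{itemize}
\item[(a)] $X$ is a compact K\"ahler manifold,
\item[(b)] all but countably many fibres are simple, and
\item[(c)] each isogeny class of tori occurs over only countably many points of $S$.
\end{itemize}
\end{theorem}

\begin{proof}
If $n$ is even, write $n=2d$ with $d\geq2$.
If $n$ is odd, write $n=dmr$ with $d,m,r\geq3$.
Let $k$ be a totally real number field of degree $d$, with real places $v_1,\dots,v_d$.
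Choose $\alpha\in k$ negative at $v_1$ and positive at the other places.
We define a $k$-vector space $V$, with a simple algebra $L$ acting on the left and its commutant $A$ acting on the right.
In both cases $V'$ is the part of $V_\R$ at $v_1$, $V''$ is the sum of the other parts, and $\Lambda\subset V$ is any lattice.

{\em For $n$ even}, let $B$ be the quaternion algebra $(-1,-\alpha)$ over $k$, so that
$$B_\R=\Mat_2(\R)\times\mathbb H^{d-1}.$$
Put $V=L=B$ and $A=B^{\mathrm{op}}$, and let $*$ be quaternionic conjugation on $L$.
Viewing $V'=\Mat_2(\R)$ as the sum of its two columns, let $\omega'$ be the sum of their area forms.
Give $V''=\mathbb H^{d-1}$ its usual inner product.
Let $\II\subset A''$ consist of the right multiplications by tuples of purely imaginary unit quaternions.

{\em For $n$ odd}, let $E=k(i)$ and let $h$ be the hermitian form $\operatorname{diag}(1,\dots,1,\alpha)$ on $E^r$.
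Put $V=\Mat_{r\times m}(E)$, $L=\Mat_r(E)$ and $A=\Mat_m(E)^{\mathrm{op}}$, and let $*$ be the $h$-adjoint on $L$.
Let $\omega'$ on $V'$ be the sum over the columns of $\operatorname{Re}h(ix,y)$.
Give $V''$ the inner product obtained by summing $\operatorname{Re}h$ over columns and places.
Let $\II\subset A''$ consist of the right multiplications by tuples of unitary conjugates of $\operatorname{diag}(i,-i,\dots,-i)$.

In both cases $\II$ is a connected real-analytic manifold of orthogonal complex structures on $V''$.
For $I\in\II$ put
$$\omega_I=\omega'\oplus\langle I\,\cdot\,,\cdot\,\rangle .$$
The $\omega_I$-adjoint on $L_\R$ is $*$.
So $G$ is given by the equation $g^*g=1$ in $L$; it is defined over $\Q$ and does not depend on $I$.
In the even case $G'=\operatorname{SL}_2(\R)$ and $\DD$ is a half plane.
In the odd case $G'=\operatorname{U}(r-1,1)$ and $\DD$ is a ball, whose points act as $-i$ on a negative line of $\C^r$ and as $i$ on its orthogonal complement.
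Thus every $I\in\II$ gives a twisted Kuga datum.
Consider the whole collection of complex structures
$$\mathcal J=\{j\oplus I:(j,I)\in\DD\times\II\}.$$

{\em Claim 1. If $U\subseteq V$ is a rational subspace and $U_\R$ is stable under every $J\in\mathcal J$, then $U=0$ or $U=V$.}

Let $R\subseteq\End_\Q(V)$ be the algebra of endomorphisms preserving $U$.
Then $R_\R$ contains the differences of elements of $\mathcal J$.
Varying only $j$, these differences span a nonzero $G'$-invariant subspace of the simple Lie algebra $\mathfrak{sl}_2(\R)$ or $\mathfrak{su}(r-1,1)$ inside $L_{v_1}$, hence all of it.
Varying only the $v_2$-component of $I$, they likewise span $\operatorname{Im}\mathbb H$ or $\mathfrak{su}(m)$ inside $A_{v_2}$.
Each of these Lie algebras generates the ambient real associative algebra.
This is clear in the even case.
In the odd case it follows from the density theorem after complexifying, because the standard representation of $\mathfrak{sl}_\ell(\C)$ is not isomorphic to its dual when $\ell\geq3$.

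So $R_\C$ contains a simple factor of $L\otimes_\Q\C$ and a simple factor of $A\otimes_\Q\C$.
The group $\operatorname{Aut}(\C)$ preserves $R_\C$, and permutes the simple factors of each of these two algebras transitively.
Hence $R$ contains $L$ and $A$.
As $V$ is a simple bimodule, Claim~1 follows.

{\em Claim 2. An alternating form $\phi$ invariant under every $J\in\mathcal J$ polarises none of them.}

If it polarised one, the symmetric forms $\phi(x,Jy)$ would all be nondegenerate, and so all positive definite by connectedness.
But there are $I_0,I_1\in\II$ and $0\neq x\in V''$ with $I_1x=-I_0x$.
In the even case take $I_1=-I_0$.
In the odd case interchange the first two diagonal entries, and take $x$ supported in the first column.
Since $\phi(x,I_0x)$ and $\phi(x,I_1x)$ cannot both be positive, Claim~2 follows.

Now consider the countably many conditions ``$U_\R$ is $J$-stable'' and ``$\phi$ is $J$-invariant'', for rational subspaces $U$ and rational alternating forms $\phi$.
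Discard those that hold identically on $\mathcal J$.
Each remaining condition defines a nowhere dense closed subset of $\DD\times\II$, so some $(j_0,I)$ satisfies none of them.
By the two claims and Fact~\ref{simple}(b), any $J\in\mathcal J$ satisfying none of them defines a simple torus.

Fix this $I$ and let $\KK\to M$ be the corresponding family.
Choose a smooth connected curve $S\subseteq M$ through the image of $j_0$, and let $X$ be the restriction of $\KK$ to $S$.
Then~(a) holds, and~(c) follows from~\eqref{countable}.
Our conditions are complex-analytic in $j$: they say that $U_\C\cap\ker(J+i)$ has dimension at least $\frac12\dim U$, or that $\ker(J+i)$ is $\phi$-isotropic.
Lift $S\subseteq M$ to a map $\widetilde S\to\DD$ passing through $j_0$.
Each remaining condition fails at $j_0$, so holds only on a discrete subset of $\widetilde S$.
This gives~(b).
\end{proof}

\begin{remark}
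For the fivefold, one may take $B=(-1,\sqrt2)$ over $\Q(\sqrt2)$.
The fibres are quotients of $\Mat_2(\R)\times\mathbb H$ by an order of $B$.
Their complex structure is a varying left multiplication on the first factor and a fixed, sufficiently general, right multiplication on the second.
By~\cite[Th\'eor\`eme~1.1]{campana06} the general fibre cannot be irreducible in weight two.
This also answers the question, raised in Section~3 of that paper, whether all simple tori are.
\end{remark}

\bigskip
\section{Multidimensionality of compact K\"ahler manifolds}
\label{modeltheory}

\noindent
Here we draw the model-theoretic consequences.
Readers interested only in the geometry can go on to Section~\ref{tori}.
Our reference for stability theory is~\cite{pillay}.

We work in a saturated elementary extension of $\CC$.
A stable theory is {\em multidimensional} if some nonalgebraic stationary type is orthogonal to $\emptyset$.
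A superstable theory has the {\em dimensional order property} (DOP) if there are a-models $N_0\preceq N_1,N_2$, with $N_1$ and $N_2$ independent over $N_0$, and a nonalgebraic type over the a-prime model over $N_1\cup N_2$ that is orthogonal to both $N_1$ and $N_2$.
Recall also the usual test: a stationary type $p_s$ over $s$ is orthogonal to a model $N$ if it is orthogonal to its conjugate $p_t$, where $t$ realises $\tp(s/N)$ and is independent from $s$ over $N$.

\begin{lemma}
\label{orthogonal}
Let $X\to S$ be as in Theorem~\ref{existence}, and let $s,t$ be independent generic points of $S$ over $\CC$.
Then $X_s$ and $X_t$ are orthogonal strongly minimal sets.
\end{lemma}

\begin{proof}
The finite members of a definable family in $\CC$ have bounded size, so being infinite is a definable condition.
Suppose an instance of a formula $\varphi$ defines an infinite and co-infinite subset of $X_s$.
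The set of points of $S$ over which some instance of $\varphi$ does so is definable in $\CC$ and contains $s$, so it is cofinite.
But all but countably many standard fibres are strongly minimal.
Hence $X_s$ is strongly minimal, and so is $X_t$.

If they were nonorthogonal, an instance of some formula would define an infinite subset of $X_s\times X_t$ with finite fibres over both factors.
The same would then be true over all points of a nonempty Zariski open subset of $S^2$.
By Theorem~\ref{existence}, that subset contains a standard pair whose fibres are simple and not isogenous.
This contradicts Fact~\ref{simple}(c).
\end{proof}

\begin{corollary}
\label{dop}
$\Th(\CC)$ is multidimensional and has the DOP.
There is a compact K\"ahler fivefold whose theory, in a countable language witnessing essential saturation, has $2^\kappa$ models of cardinality $\kappa$ for every uncountable $\kappa$.
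\end{corollary}

\begin{proof}
Let $p_s$ be the generic type of $X_s$.
By Lemma~\ref{orthogonal}, $p_s$ is orthogonal to every model over which $s$ is generic.
In particular it is orthogonal to $\CC$, and so to $\emptyset$.

To obtain the DOP we use the field structure on the base (compare~\cite{ps}).
Fix a finite map $\nu:S\to\mathbb P^1$.
Take a-models $N_1,N_2$ independent over an a-model $N_0$, with points $a_i\in N_i\setminus N_0$ of the affine line, and choose $s$ with $\nu(s)=a_1+a_2$.
Then $s$ is algebraic over $N_1\cup N_2$ and generic over each $N_i$.
So $p_s$ witnesses the DOP.

The curve $S$ embeds in $X$ as the zero section.
Hence everything used above is interpretable in $X$ alone, and we may include it in a countable language witnessing essential saturation.
The resulting theory is $\omega$-stable with the DOP, and the number of its models is given by Shelah's theorem~\cite[Chapter~X]{shelah}.
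Take $n=4$.
\end{proof}

\bigskip
\section{Families of simple tori and Kummer manifolds}
\label{tori}

\noindent
We now prove a converse to the construction of Section~\ref{kuga}.

\begin{proposition}
\label{structure}
Consider a variation over a Zariski open subset $S_0$ of a compact K\"ahler manifold.
Suppose $J_s$ is not constant and some $T_{s_0}$ is simple, of dimension $n$.
Then $n$ is admissible.
Moreover, over a finite unramified covering $S_1$ of $S_0$, the family is the pullback of a twisted Kuga family by a nonconstant holomorphic map $S_1\to M$.
\end{proposition}

\begin{proof}
Let $A$ be the commutant of the monodromy and $E$ its centre.
By Fact~\ref{fixedpart}, $\delta=[J_s,\cdot\,]$ is a derivation of the semisimple algebra $A_\R$, independent of $s$.
It is therefore inner, and vanishes on $E$.
So $E$ embeds in $\End(T_{s_0})\otimes\Q$, which is a division algebra.
Thus $E$ is a field and $A$ is simple, of dimension $m^2$ over $E$, say.
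Decomposing according to the embeddings $\tau:E\to\C$, we have
$$V_\C=\bigoplus_\tau V_\tau,\qquad V_\tau=P_\tau\otimes W_\tau,\qquad A_\tau=\End(P_\tau).$$
Here $\dim P_\tau=m$, the number $r=\dim W_\tau$ does not depend on $\tau$, and
\begin{equation}
\label{count}
2n=[E:\Q]\,mr.
\end{equation}

Let $b_\tau\in A_\tau$ be the traceless element inducing $\delta$ on $A_\tau$.
Then on $V_\tau$
$$J_s=b_\tau\otimes1+1\otimes c_{\tau,s}$$
for some $c_{\tau,s}\in\End(W_\tau)$.
The trace of $J_s$ on $V_\tau$ lies in $i\Z$, so the trace of $c_{\tau,s}$ is independent of $s$.
Reading $J_s^2=-1$ in $(\End(P_\tau)/\C)\otimes(\End(W_\tau)/\C)$, we find that $b_\tau=0$ or $c_{\tau,s}$ is scalar.
There are thus two kinds of embedding.
\begin{itemize}
\item If $b_\tau=0$, then every $J_s|V_\tau$ commutes with $A_\tau$.
\item If $b_\tau\neq0$, then $J_s|V_\tau$ belongs to $A_\tau$ and is independent of $s$.
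\end{itemize}
As $\delta$ is real, each kind is closed under complex conjugation.
We obtain $A_\R=A'\times A''$ and $V_\R=V'\oplus V''$, with $J_s=j_s\oplus I$, where $j_s$ is $A'$-linear and $I\in A''$.
Since $J_s$ is not constant, $V'\neq0$ and $r\geq2$.

Let $\Psi$ be the $\Q$-vector space of monodromy-invariant bilinear forms on $V$.
Then
$$\Psi_\R=\{\omega(a\,\cdot\,,\cdot\,):a\in A_\R\}.$$
So the group $G$ of Definition~\ref{datum} consists of the $A$-linear automorphisms fixing every element of $\Psi$, and is defined over $\Q$.
If $V''$ were zero, $J_{s_0}$ would lie in $G(\R)$.
An alternating form in $\Psi$ close to $\omega$ would then be a rational polarisation of $T_{s_0}$, which is impossible.
Hence $V''\neq0$ and $m\geq2$.

The $\omega$-adjoint $\dagger$ preserves the monodromy group, hence $A_\R$, hence $E_\R$.
Since $E_\R$ commutes with $J_s$, on $E_\R$ it is also the adjoint for a positive definite inner product.
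So it fixes the primitive idempotents of $E_\R$, and is complex conjugation on each factor isomorphic to $\C$.
In particular $V'$ and $V''$ are orthogonal.
We have now verified all of Definition~\ref{datum}.
The monodromy lies in $G(\R)\cap\GL(\Lambda)$, so on a finite unramified covering $S_1$ it lies in $\Gamma$.
Then $s\mapsto j_s$ induces the required map $S_1\to M$.

It remains to see that $n$ is admissible.
On $E_\R$, the involution $\dagger$ is also the adjoint for any nondegenerate element of $\Psi$, by the description of $\Psi_\R$.
So $\dagger$ preserves $E$, and it induces complex conjugation under every embedding.
It follows that $E$ is totally real or totally imaginary.
The number $d$ of its archimedean places is at least two, since $V'$ and $V''$ are both nonzero.
If $E$ is totally imaginary, \eqref{count} reads $n=dmr$ with all three factors at least two.
If $E$ is totally real, each $V_\tau$ is defined over $\R$, so $i$ and $-i$ have equal multiplicities as eigenvalues of $J_s|V_\tau$.
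An embedding of the first kind shows that $r$ is even, and one of the second kind that $m$ is even.
Then $n=2d(m/2)(r/2)$ is even and at least $4$.
\end{proof}

A manifold is {\em Kummer} if it is bimeromorphic to the quotient of a torus by a finite group.
To treat Kummer fibres we must recover a variation from the bimeromorphic data.

\begin{lemma}
\label{kummervariation}
Suppose the general fibre of a fibration $f:X\to S$ is simple and Kummer.
Then there is a variation over a finite unramified covering $S_1$ of a nonempty Zariski open subset of $S$ such that, for general $s\in S_1$, the fibre $X_s$ is bimeromorphic to a finite quotient of $T_s$.
If $J_s$ is constant then $f$ is isotrivial.
\end{lemma}

\begin{proof}
We first find a divisor $\Delta\subset X$ containing all divisors of the general fibre.
By Fact~\ref{douady}, a prime divisor of a general fibre lies in a component of $D(X/S)$ that maps onto $S$.
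Such a component is generically finite over $S$ by Fact~\ref{simple}(a), so its members sweep out a prime divisor of $X$ dominating $S$.
There are countably many prime divisors of $X$ obtained in this way, and distinct ones have no common component on a general fibre.
By Fact~\ref{simple}(a) again, they are finite in number.
Let $\Delta$ be their union.

Blowing up inside $\Delta$ and taking the total transform, we may assume that $\Delta$ has simple normal crossings.
Over a nonempty Zariski open $S_0\subseteq S$, the map $f$ is smooth and $\Delta$ has relative normal crossings.
The manifolds $X_s^\circ=X_s\setminus\Delta$ then form a differentiable fibre bundle over $S_0$.

Let $s$ be general, with $X_s$ bimeromorphic to $T/H$.
The torus $T$ is simple, and we may assume that $H$ acts faithfully and contains no nontrivial translation.
Neither $T$ nor $T/H$ has an infinite proper analytic subset.
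So $H$ acts freely off a finite set.
Also, the graph of $X_s\dashrightarrow T/H$ is finite over $X_s$, so this map is holomorphic.
It is an isomorphism off a finite subset of $T/H$, and contracts every divisor.
Since $\Delta$ contains all divisors of $X_s$, removing from $X_s^\circ$ an analytic set of codimension at least two leaves $(T\setminus Z)/H$, where $Z$ is finite and $H$ acts freely on $T\setminus Z$.
Such removals affect neither $\pi_1$ nor $H^2$.
Hence $\Pi=\pi_1(X_s^\circ)$ is an extension
$$1\to\Lambda\to\Pi\to H\to1,\qquad\Lambda=\pi_1(T),$$
with $H$ acting faithfully on $\Lambda$.
The subgroup $\Lambda$ is characteristic, being the set of elements with finitely many conjugates.
For the corresponding covering $Y_s^\circ\to X_s^\circ$ we have
\begin{equation}
\label{cohomology}
H_1(Y_s^\circ,\Z)=\Lambda,\qquad H^2(Y_s^\circ,\R)={\textstyle\bigwedge^2}\Lambda_\R^*.
\end{equation}
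By local triviality, the descriptions of $\Pi$ and of these groups hold for every $s\in S_0$.

The outer action of $\pi_1(S_0)$ on $\Pi$ gives a homomorphism to $N/H$, where $N$ is the normaliser of $H$ in $\GL(\Lambda)$.
The level $3$ subgroup of $N$ is torsion-free, so it embeds in $N/H$, with finite index.
Over a finite unramified covering $S_1\to S_0$ the homomorphism therefore lifts to $\rho:\pi_1(S_1)\to\GL(\Lambda)$.

Over a small ball $U\subset S_1$, the $Y_s^\circ$ form a Galois covering of $X_U\setminus\Delta$.
By the Grauert--Remmert theorem it extends to a finite normal covering $Y\to X_U$.
Because $\Delta$ has relative normal crossings, $Y\to U$ is a product locally on $Y$.
A resolution $\widehat Y$ that is functorial for smooth morphisms~\cite[Theorem~3.45]{kollar} is thus smooth over $U$.
Its fibres are projective over those of $f$, so they are K\"ahler.
For general $s$, the fibre $\widehat Y_s$ is a modification of the torus $T$ above.
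Hence $\Lambda\to H_1(\widehat Y_s,\Z)$ is an isomorphism for general $s$, and so for all $s\in U$.
The Albanese tori of the $\widehat Y_s$ now give a holomorphic family of complex structures $J_s$ on $\Lambda_\R$, with $T_s\cong T$ for general $s$.
Given a path from a base point to $s$, the identification with $\Lambda$ is ambiguous only by $H$, and $H$ commutes with $J_s$.
So the $J_s$ are well defined on $\widetilde S_1$, and are $\rho$-equivariant.

Let $\kappa$ be a K\"ahler form on $X$.
By~\eqref{cohomology}, its pullback to $Y_s^\circ$ defines an alternating form $\omega$ on $\Lambda_\R$.
This form is $H$-invariant and locally constant in $s$, hence $\rho$-invariant.
For general $s$ it is the class of the direct image on $T_s$ of the pullback of $\kappa$ to $\widehat Y_s$.
That direct image is a closed positive $(1,1)$-current, and is a K\"ahler form on a dense open set.
Its average under translations is a positive definite constant form in the same class.
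So $\omega$ polarises $J_s$ for general $s$, and then for all $s$ by continuity and nondegeneracy.
We have constructed the variation.

Finally, for general $s$, the fibre $X_s$ is bimeromorphic to the quotient of $(\Lambda_\R,J_s)$ by an affine action of $\Pi$ that extends the translation action of $\Lambda$.
Two such actions have the same linear part and differ by a cocycle of $H$ with values in $\Lambda_\R$.
As $H^1(H,\Lambda_\R)=0$, they are conjugate by a translation.
So if $J_s$ is constant, $f$ is isotrivial.
\end{proof}

\begin{proposition}
\label{kummer}
Suppose $f:X\to S$ is a non-isotrivial fibration whose general fibre is simple and Kummer, of dimension $n$.
Then $n$ is admissible.
There are a generically finite surjection $S'\to S$ from a compact K\"ahler manifold, a twisted Kuga family $\KK\to M$, and a nonconstant holomorphic map $\mu:S'\to M$, such that $X_s$ is bimeromorphic to a finite quotient of $\KK_{\mu(s)}$ for general $s\in S'$.
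\end{proposition}

\begin{proof}
Lemma~\ref{kummervariation} and Proposition~\ref{structure} give all of this over a finite unramified covering $S_1$ of a Zariski open subset of $S$.
Extend $S_1$ to a finite normal covering of $S$ and resolve singularities to get $S'$.
By Lemma~\ref{compact}, $M$ is compact and Kobayashi hyperbolic.
So $\mu:S_1\to M$ extends holomorphically to $S'$, by Kwack's theorem~\cite{kwack}.
\end{proof}

\bigskip
\section{Isotriviality for fibres of symplectic type}

\noindent
A holomorphic form on a compact manifold induces one on the smooth locus of any bimeromorphic variety.

\begin{definition}
A non-projective compact K\"ahler manifold is of {\em symplectic type} if it is bimeromorphic to a normal variety $F$ with rational singularities in such a way that each of its nonzero holomorphic $2$-forms is nondegenerate at every smooth point of $F$.
\end{definition}

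As in~\cite{campana06}, we start from a $2$-form on the total space.
Instead of using a Torelli theorem, we put the singular models into a local family and use the form as a connection there.
The family is provided by the following result.

\begin{fact}[{Koll\'ar--Mori~\cite[Proposition~11.4]{km}}]
\label{blowdown}
Let $\pi_0:X_0\to F$ be a holomorphic map of compact complex spaces with $\pi_{0*}\mathcal O=\mathcal O$ and $R^1\pi_{0*}\mathcal O=0$.
For every deformation $\mathcal X\to U$ of $X_0$ there are, after shrinking $U$, a flat proper deformation $\FF\to U$ of $F$ and a holomorphic map $\mathcal X\to\FF$ over $U$ extending $\pi_0$.
\end{fact}

\begin{proposition}
\label{symplectic}
If $f:X\to S$ is a fibration and $X_s$ is of symplectic type for a large set of $s$, then $f$ is isotrivial.
\end{proposition}

\begin{proof}
For each regular value $s$ in the large set, choose a model $F_s$ as in the definition.
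By Hironaka's Chow lemma~\cite{hironaka} there is a proper analytic subspace $C_s\subset X_s$, which we may take nonempty, whose blow-up maps holomorphically to $F_s$.
Apply Lemma~\ref{spread}(a) to the set $\Xi$ of these subspaces, and let $S'\to D$ be a K\"ahler modification.
Resolve the main component of $X\times_SS'$ so that the ideal of the universal subspace becomes invertible.
This gives a fibration $X'\to S'$.
For $d$ in a nonempty Zariski open set, lying over $s\in S$, the fibre $X'_d$ is smooth, and is a modification of $X_s$ dominating the blow-up of the subspace parametrised by $d$.
That open set contains a point over $\Xi$.
So some regular value $0\in S'$ has a non-projective fibre with a bimeromorphic {\em morphism} $\pi_0:X'_0\to F$ onto a model as in the definition.

Some holomorphic $2$-form $\sigma$ on $X'$ has nonzero restriction to $X'_0$.
Indeed, otherwise the image of $H^2(X',\R)$ in $H^2(X'_0,\R)$ would be of type $(1,1)$, and a rational class close to a K\"ahler class of $X'$ would make $X'_0$ projective.
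(This is Voisin's argument in~\cite[Proposition~2.1]{campana06}.)

Since $F$ has rational singularities, Fact~\ref{blowdown} gives a ball $U$ around $0$ and a map $\pi:X'_U\to\FF$ over $U$.
Shrinking $U$, we may assume that $f$ induces a smooth map $X'_U\to U$, and that $\FF$ and its fibres are normal and connected.
Let $R\subset X'_U$ be the analytic set of points at which either $\pi$ is not locally biholomorphic or $\sigma$ is degenerate on the fibre.
Put $Z=\pi(R)$, an analytic subset of $\FF$.

The map $\pi_0$ is an isomorphism over the complement of an analytic set of codimension at least two in $F$.
At a point of that complement $F$ is smooth, so $\FF\to U$ is a submersion by flatness.
At the point above it, $\pi$ is therefore locally biholomorphic, and $\sigma$ is nondegenerate on the fibre by the choice of $F$.
Thus $Z\cap F$ has codimension at least two in $F$.
By semicontinuity of fibre dimension, after shrinking $U$ the same is true in every fibre.
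Over the connected space $\FF\setminus Z$, the map $\pi$ is a proper local biholomorphism, of degree one as we see on $F$.
So it is an isomorphism there.
In particular $X'_t$ is bimeromorphic to $\FF_t$ for all $t\in U$.

Now $\FF\setminus Z$ is smooth over $U$, and carries a holomorphic $2$-form that is nondegenerate on the fibres.
Each co-ordinate vector field on $U$ therefore has a unique holomorphic lift that is $\sigma$-orthogonal to the fibres.
Since $\FF$ is normal and $Z$ has codimension at least two, these lifts extend to derivations of $\mathcal O_\FF$.
Such derivations have local holomorphic flows~\cite{kaup}.
As $\FF\to U$ is proper, composing the flows gives isomorphisms $F\cong\FF_t$ for all $t$ near $0$.

The fibres of $f$ over some nonempty open subset of $S$ are thus bimeromorphic to $X'_0$.
An open set is large, so Lemma~\ref{spread}(b), applied to $X$ and $X'_0\times S$, finishes the proof.
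\end{proof}

\bigskip
\section{Fibrations with simple fibres}
\label{final}

\noindent
By a {\em Calabi--Yau model} of a manifold we mean a bimeromorphic normal K\"ahler variety with log terminal singularities and numerically trivial canonical class.
A good minimal model of a simple manifold is such a model: in the absence of meromorphic functions, a semiample line bundle is torsion.

\begin{fact}[{Bakker--Guenancia--Lehn~\cite[Theorem~A]{bgl}}]
\label{decomposition}
A Calabi--Yau model has a finite covering, unramified in codimension one, that is a product of factors of three kinds:
\begin{itemize}
\item a torus;
\item irreducible Calabi--Yau varieties of dimension at least three, whose smooth loci carry no nonzero holomorphic $2$-form;
\item irreducible symplectic varieties, on whose smooth loci the holomorphic $2$-forms are the multiples of one symplectic form.
\end{itemize}
\end{fact}

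The following consequence is well known; compare~\cite[Section~2]{campana26}.

\begin{lemma}
\label{dichotomy}
A simple compact K\"ahler manifold with a Calabi--Yau model $F$ is Kummer or of symplectic type.
\end{lemma}

\begin{proof}
The covering $\widetilde F\to F$ of Fact~\ref{decomposition} is simple, so it has just one factor.
If $\widetilde F$ is a torus, then by purity of the branch locus so is its Galois closure over $F$, and the manifold is Kummer.
Suppose not.
The manifold is not projective, so by Kodaira's criterion it has nonzero holomorphic $2$-forms.
Any one of them pulls back to a nonzero form on the smooth locus of $\widetilde F$.
Hence $\widetilde F$ is of the third kind and the pullback is symplectic.
By purity $\widetilde F\to F$ is unramified over the smooth locus of $F$, so the form is nondegenerate there.
Finally, log terminal singularities are rational.
\end{proof}

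\begin{theorem}
\label{classification}
Let $f:X\to S$ be a fibration whose general fibre is simple, of dimension $n$, and has a Calabi--Yau model.
Then exactly one of the following holds.
\begin{itemize}
\item[(a)] $f$ is isotrivial.
\item[(b)] There are a generically finite surjection $S'\to S$ from a compact K\"ahler manifold, a twisted Kuga family $\KK\to M$, and a nonconstant holomorphic map $\mu:S'\to M$, such that $X_s$ is bimeromorphic to a finite quotient of $\KK_{\mu(s)}$ for general $s\in S'$.
\end{itemize}
Case~(b) occurs for some such $f$ if and only if $n$ is admissible.
It never occurs when $S$ has algebraic dimension zero.
\end{theorem}

\begin{proof}
If the set of fibres of symplectic type is large, Proposition~\ref{symplectic} gives~(a).
Otherwise the general fibre is Kummer by Lemma~\ref{dichotomy}, and Proposition~\ref{kummer} gives either~(a), or~(b) with $n$ admissible.
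In case~(b) the general fibres fall into uncountably many isogeny classes, by~\eqref{countable} and Fact~\ref{simple}(c).
So the two cases exclude each other.
Theorem~\ref{existence} realises~(b) for each admissible $n$.
Since $M$ is projective, in case~(b) $S'$ has positive algebraic dimension, and hence so does $S$.
\end{proof}

\begin{remark}
\label{status}
Simple K\"ahler surfaces are bimeromorphic to tori or K3 surfaces, and simple K\"ahler threefolds are Kummer~\cite{chp,dasou}.
So, with no further hypothesis, fibrations with simple fibres of dimension at most three are isotrivial, and our fivefold has the least possible dimension.

In higher dimensions we do not prove that Calabi--Yau models exist, but their existence follows from recent preprints.
A simple K\"ahler manifold has pseudo-effective canonical class by Ou~\cite{ou}.
That class has numerical dimension zero by~\cite[Theorem~2.13]{oai-abundance}, whose subadditivity assumption is supplied by~\cite{oai-iitaka}.
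Matsumura and Zhong~\cite[Theorems~6.1 and~6.3]{mz} then provide the model.
We have not verified these preprints, and so have kept the hypothesis explicit.
Granting them, Theorem~\ref{classification} covers every fibration with simple general fibre, and proves~\cite[Conjecture~3(2)]{campana26}.
\end{remark}

We end with the statement that replaces the nonmultidimensionality conjecture.

\begin{corollary}
Assume that every simple compact K\"ahler manifold has a Calabi--Yau model.
Then every minimal type of $\Th(\CC)$ is nonorthogonal either to $\emptyset$, or to the generic type of a strongly minimal nonstandard fibre of a twisted Kuga family.
In particular, every trivial minimal type is nonorthogonal to $\emptyset$, and every minimal type is nonorthogonal to a type with parameters from the projective line.
\end{corollary}

\begin{proof}
Up to parallelism and interdefinability, a minimal type $p$ is the generic type of the generic fibre $X_b$ of a fibration whose general fibre is a curve or is simple; see~\cite[Sections~1 and~5]{mp}.
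In the case of curves, $p$ is nonorthogonal to the projective line~\cite{ret}.
Otherwise apply Theorem~\ref{classification}.
By Lemma~\ref{spread}(b), the isogenies it provides can be taken from one definable family over a nonempty Zariski open set.
They therefore exist over the generic point as well.

In case~(a), $p$ is then nonorthogonal to the generic type of a standard fibre, so to $\emptyset$.
In case~(b) it is nonorthogonal to the generic type of $\KK_{\mu(b')}$, where $b'\in S'$ lies over $b$.
This fibre is strongly minimal by the argument of Lemma~\ref{orthogonal}.
It is a group, so $p$ is not trivial, and its parameter lies in the projective variety $M$.
\end{proof}

\end{document}
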